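\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sT}{\mathsf T}
\newcommand{\sR}{\mathsf R}
\newcommand{\sH}{\mathsf H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\re}{\operatorname{Re}}

\title{\bf Vacuum and concentration in one-dimensional gas flows with small, slowly decaying initial perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether a uniformly small perturbation of a polytropic gas at rest on the line stays bounded and away from vacuum. For the Navier--Stokes--Fourier equations, this is known when the perturbation belongs to $H^1$. We prove that it fails for arbitrarily small smooth perturbations which decay more slowly: the density and the temperature can both approach $0$ and $+\infty$ at large times. The proof rests on a construction of smooth solutions of the full Euler equations which start uniformly close to a constant state and reach any prescribed pressure without forming a shock. For the Euler equations, it follows that a vacuum can form in finite time from uniformly small data, and that some small continuous data have no entropy solution with values in a compact set of states, even for a short time.
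\end{abstract}

\section{Introduction}\label{intro}

We consider the Cauchy problem for the equations of a viscous heat-conducting gas, written in mass coordinates:
\begin{equation}\label{nsf}
\left\{\begin{array}{l}
v_t-u_x=0,\qquad u_t+p_x=\Big(\dfrac{\mu u_x}{v}\Big)_x,\\[8pt]
\Big(\dfrac{\theta}{\gamma-1}+\dfrac{u^2}2\Big)_t+(pu)_x=\Big(\dfrac{\kappa\theta_x+\mu uu_x}{v}\Big)_x,
\end{array}\right.\qquad t>0,\ x\in\R.
\end{equation}
Here $v>0$ is the specific volume, $\rho=1/v$ the density, $u$ the velocity, $\theta>0$ the temperature and $p=\theta/v$ the pressure. The exponent $\gamma>1$ is arbitrary. When $\mu$ and $\kappa$ are positive constants, \eqref{nsf} is the Navier--Stokes--Fourier system, and when $\mu=\kappa=0$ it is the Euler system. We write $U=(v,u,\theta)$, and we take initial conditions $U_0$ close to the rest state $\overline U=(1,0,1)$. The question is whether the smallness of $\|U_0-\overline U\|_{L^\infty}$ gives any control of the solution. We prove that it gives neither upper bounds nor positive lower bounds for $\rho$ and $\theta$.

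In the viscous case, the situation is well understood if $U_0-\overline U\in H^1(\R)$. Kazhikhov \cite{ka} proved that the solution is then global. Jiang \cite{ji1,ji2} obtained upper and positive lower bounds for the density which are independent of time. Li and Liang \cite{ll} obtained such bounds for the temperature, together with uniform convergence to $\overline U$. These results require no smallness, but they use the finiteness of the total relative entropy. They leave open the case of perturbations which are not square integrable. By scaling, a time-independent bound in terms of $\|U_0-\overline U\|_{L^\infty}$ would also be independent of the size of the viscosity. This is the estimate that one would need in order to construct bounded Euler flows by vanishing viscosity.

In the inviscid case, Glimm's theorem \cite{g} applies to data of small total variation. For genuinely nonlinear systems of two equations, Glimm and Lax \cite{gl} showed that small oscillation is enough (see also \cite{bcm}), and bounded solutions of the isentropic system exist even for large data \cite{dp2}. The amplitude can blow up for certain systems of three equations \cite{bj,je,jmr}, but these systems were designed for that purpose; we refer to the survey \cite{br}. For smooth solutions of the Euler system, the upper bounds of \cite{cyz} and the lower bounds for the density of \cite{cpz} require an entropy of finite total variation. In the physics literature, Zababakhin \cite{za} predicted that a strong shock can be amplified without limit by alternating light and heavy layers of decreasing thickness, see also \cite{kkr}. We too use layers at geometrically decreasing scales. However, their contrast is arbitrarily weak, our flows contain no shock, and the pressure can be driven in either direction.

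Our first result concerns the viscous problem.

\begin{theo}\label{th1}
Let $\gamma>1$, $\mu,\kappa>0$, $\eps>0$ and $r\in\mathbb N$. There is a smooth initial condition $U_0$ with
$$\|U_0-\overline U\|_{L^\infty(\R)}+\|U_0'\|_{H^r(\R)}\le\eps,\qquad U_0(x)\to\overline U\ \hbox{ as }|x|\to\infty,$$
for which the following holds. Problem \eqref{nsf} has a global smooth solution, such that $1/v$, $1/\theta$, $U$ and all derivatives of $U$ are bounded in every strip $[0,T]\times\R$, and
$$\limsup_{t\to\infty}\,\sup_x\rho=\limsup_{t\to\infty}\,\sup_x\theta=+\infty,\qquad
\liminf_{t\to\infty}\,\inf_x\rho=\liminf_{t\to\infty}\,\inf_x\theta=0.$$
\end{theo}

Thus all four bounds of \cite{ji1,ji2,ll} are lost when the single assumption $U_0-\overline U\in L^2(\R)$ is removed. The tail of $U_0$ is made of flatter and flatter pieces, on which diffusion is negligible for longer and longer times. The comparison of a slowly decaying tail with the dynamics without diffusion was used for KPP equations in \cite{hr}; here an energy estimate takes the place of the maximum principle. What we need from the inviscid dynamics is the following result, whose proof occupies most of the paper.

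\begin{theo}\label{th2}
Let $\gamma>1$, $\eps>0$ and $P\in(0,+\infty)$. There is a $C^\infty$ solution of the Euler system in some strip $[0,T]\times\R$, equal to $\overline U$ for large $|x|$, such that $\|U_0-\overline U\|_{L^\infty(\R)}\le\eps$ and $p(T,x)=P$ for some $x\in\R$.
\end{theo}

Since $pv^\gamma$ does not depend on $t$ for a smooth solution, the density and the temperature at this point are comparable to $P^{1/\gamma}$ and $P^{1-1/\gamma}$. The absence of shocks matters for two reasons. It allows us to pass to the viscous equations, and it makes the solution unique in a large class. By a \emph{bounded entropy solution} we mean a weak solution of the Euler system, with values in a compact subset of $\{v>0,\ \theta>0\}$, which satisfies $\partial_t\ln(pv^\gamma)\ge0$ in the weak sense, initial condition included.

\begin{cor}\label{cor1}
Let $\gamma>1$ and $\eps>0$, and consider the Euler system.

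$a)$ There are $T_*<\infty$ and a weak solution in $[0,T_*)\times\R$ with $\|U_0-\overline U\|_{L^\infty}\le\eps$, such that $pv^\gamma$ is independent of $t$, the functions $\ln p$ and $u$ are bounded and Lipschitz in $[0,T]\times\R$ for all $T<T_*$, and $\liminf_{t\to T_*}\inf_x\rho=0$.

$b)$ There is a continuous initial condition, equal to $\overline U$ for large $|x|$ and such that $\|U_0-\overline U\|_{L^\infty}\le\eps$, which has no bounded entropy solution in $[0,T]\times\R$, for any $T>0$.
\end{cor}

No assumption of bounded variation or of existence of traces is made in part~b).

Let us describe the mechanism behind Theorem~\ref{th2}. A sharp compression wave of small amplitude $\delta$ first crosses a long stack of weak entropy layers. The stack acts as a linear filter, as in the theory of O'Doherty and Anstey \cite{fgps,oa}. We design it so that the transmitted wave consists of a precursor, which changes the pressure by an amount of order $\delta$ and of a prescribed sign, followed by a linear ramp. The ramp then steepens in a homogeneous gas. Just before it breaks, it is again a sharp compression wave of amplitude comparable to $\delta$, but at a much smaller scale and at a different pressure level. It then enters a smaller stack, and so on. Each step is so much shorter than the previous one that the waves left behind have no time to break. The focusing of a ramp is unstable, so each stack has to be adapted to the wave that it receives. A fixed point argument makes all these choices compatible.

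\medskip
\noindent{\bf Outline of the paper.} The filters are built in Section~\ref{sec2}. Section~\ref{sec3} contains the nonlinear analysis and the proofs of Theorem~\ref{th2} and Corollary~\ref{cor1}. Theorem~\ref{th1} is proved in Section~\ref{sec4}.

\section{Transmission through weakly layered media}\label{sec2}

For a smooth solution of the Euler system, write $v=m^2p^{-1/\gamma}$, where $m=e^\sigma$ does not depend on $t$. We call $\sigma$ the \emph{medium}; it will always satisfy $|\sigma|\le1$. In the variables
$$\Phi=p^{\frac{\gamma-1}{2\gamma}},\qquad\Psi=\frac{\gamma-1}{2\sqrt\gamma}\,u,\qquad dy=\frac{m\,dx}{\sqrt\gamma},$$
the system is equivalent to
\begin{equation}\label{euler}
m\Phi_t+c\Psi_y=0,\qquad\Psi_t+mc\,\Phi_y=0,\qquad c=\Phi^n,\quad n=\frac{\gamma+1}{\gamma-1}.
\end{equation}
Given an amplitude $\delta>0$, set $D_\pm=\partial_t\pm c\,\partial_y$, $q=\sigma'(y)/2$, $g=m^{-1/2}c^{1/2}/\Phi$, and
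$$\alpha=\frac{n\,(m^{1/2}\Phi_t+m^{-1/2}\Psi_t)}{2\delta\sqrt c},\qquad
\beta=\frac{n\,(m^{1/2}\Phi_t-m^{-1/2}\Psi_t)}{2\delta\sqrt c}.$$
Differentiating \eqref{euler} in $t$ gives a form of the Riccati equations of \cite{la,ch}:
\begin{equation}\label{ric}
\begin{array}{ll}
D_+\alpha=\delta g\alpha^2+cq\beta,\qquad& D_-\beta=\delta g\beta^2-cq\alpha,\\[3pt]
c_t=\delta cg(\alpha+\beta),& c_y=-\delta g(\alpha-\beta).
\end{array}
\end{equation}
The functions $w=\Phi+\Psi$ and $z=\Phi-\Psi$ satisfy
\begin{equation}\label{wz}
D_+w=\frac{2\delta}n(m^{-1/2}-m^{1/2})\sqrt c\,\beta,\qquad
D_-z=\frac{2\delta}n(m^{-1/2}-m^{1/2})\sqrt c\,\alpha.
\end{equation}

In this section we deal with the linear system
\begin{equation}\label{lin}
\alpha_t+\alpha_y=q\beta,\qquad\beta_t-\beta_y=-q\alpha,
\end{equation}
for a smooth medium supported in $[0,\ell]$. We use the transform $\hat f(s)=\int f(\xi)e^{-s\xi}d\xi$, and we identify a function of $s=i\omega$ with the corresponding Fourier multiplier. The \emph{scattering solution} with incident wave $f\in L^2(\R)$ is the solution of the form
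$$(\alpha,\beta)=\big(f(t-y),\sR f(t+y)\big)\ \hbox{ for }y<0,\qquad(\alpha,\beta)=\big(\sT f(t-y),0\big)\ \hbox{ for }y>\ell.$$
The multipliers $\sT$ and $\sR$ are analytic and bounded by $1$ in $\re s>0$, so they are causal, and $|\sT|^2+|\sR|^2=1$ on $i\R$. Since $\int q=0$, one has $\sT(0)=1$ and $\sR(0)=0$.

We first choose the slope that the transmitted wave should have. A \emph{model} is a real function $k_0$, supported in some interval $[0,L]$, such that, for some $c_0>0$,
\begin{equation}\label{model}
\begin{array}{c}
\hat k_0(0)=1,\qquad|\hat k_0(i\omega)|^2\le1-c_0\min(\omega^2,1)\ \hbox{ for }\omega\in\R,\\[3pt]
c_0\le(1+|s|)^{25}|\hat k_0(s)|\le c_0^{-1}\ \hbox{ for }\re s\ge0,
\end{array}
\end{equation}
and whose maximum equals $1$ and is attained exactly on an interval $I=[\xi_*,\xi_*+a]\subset(0,L)$ with $a>0$. We call $a$ the \emph{gain} and $b=\int_0^{\xi_*}k_0$ the \emph{offset}.

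\begin{lem}\label{lem1}
There are models with $a<1$ and with $b\neq0$ of either sign. There are also models with $a\ge21/20$ and $|b|$ arbitrarily small.
\end{lem}

\begin{proof}
For small $h>0$, let $B$ vanish for $\xi<0$ and be smooth and nonincreasing for $\xi\ge0$, with $B=1$ exactly on $[0,1-2h]$ and $B=0$ on $[1-h,\infty)$. Then $1-s\hat B(s)$ is the transform of a smooth probability density, so $|\hat B(s)|$ is comparable to $(1+|s|)^{-1}$ in $\re s\ge0$. Convolve $B$ with $24$ copies of $B(25\,\xi/h)$ and normalize the integral to $1$. The resulting function $B_h\ge0$ is supported in $[0,1]$, and $|\hat B_h(s)|$ is comparable to $(1+|s|)^{-25}$. It attains its maximum exactly on an interval, which carries mass $1-O(h)$. Moreover $|\hat B_h(i\omega)|\le3/|\omega|$.

We take $k_0=\sum_jd_jB_h(\cdot-j)$, where $d(X)=\sum d_jX^j$ is a real polynomial with $d(1)=1$ and without zeros in the closed unit disc. A final mass-preserving dilation makes the maximum equal to $1$; the gain is then the mass carried by $I$.

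For the second assertion, let $d(X)=(16-X)/15$. As $h\to0$, the function $|\hat k_0(i\omega)|^2$ converges in $C^2_{loc}$ to
$$\Big(1+\frac{64}{225}\sin^2x\Big)\frac{\sin^2x}{x^2},\qquad x=\frac\omega2.$$
Since $64/225<1/3$ and $x^2\ge\sin^2x+\frac13\sin^4x$, \eqref{model} holds for small $h$. Furthermore $a\to16/15$ and $b\to0$.

For the first assertion, let
$$P_\pm(X)=\frac{(1\pm3X/4)^4}{(1\pm3/4)^4},\qquad Q(X)=\iota+\frac{(1-\iota)(1-\tau)}{1-\tau X},\qquad0<\iota,\tau<1.$$
Neither function vanishes in the closed disc. On the unit circle, with $e=|1-X|^2\le4$,
$$|P_\pm Q|^2\le(1+Ce)\,\frac{(1-\tau)^2+\iota e}{(1-\tau)^2+\tau e}.$$
If $\iota$ is small and $\tau$ is close to $1$, this is at most $1-c_1e$ for some $c_1>0$. As $\tau\to1$, the Taylor coefficients of $P_\pm Q$ converge uniformly to those of $\iota P_\pm$, which are a positive multiple of $1,\pm3,\frac{27}8,\pm\frac{27}{16},\frac{81}{256}$. Let $d$ be a Taylor polynomial of $P_\pm Q$ of high degree, normalized by $d(1)=1$. By $C^2$ convergence, $d$ has no zero in the closed disc and $|d|\le1$ there. Its only largest coefficient is $d_2<1$, and $d_0+d_1$ has the sign $\pm$. Since $B_h$ is a probability density, \eqref{model} holds, and the assertion follows for small $h$.
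\end{proof}

Fix a model $k_0$ and put $\|k\|_*=\sup_\omega(1+|\omega|)^{25}|\hat k(i\omega)|$. Let $\cK$ be the set of real functions $k$ supported in $[0,L]$ with $\hat k(0)=1$ and $\|k-k_0\|_*\le\eta_0$. This set is convex, and compact in $C^2(\R)$. We fix $\eta_0>0$ so small that
\begin{equation}\label{outer}
0<|\hat k(s)|\le1\qquad\hbox{for }\re s\ge0,\ k\in\cK.
\end{equation}
This is possible by \eqref{model}. Indeed, $|\hat k|^2-|\hat k_0|^2=O(\eta_0\min(\omega^2,1))$ on $i\R$, and the Phragm\'en--Lindel\"of principle applies to $\hat k$ and to $(1+s)^{25}(\hat k-\hat k_0)$.

The next lemma says that the convolution by $k$, followed by a delay, can be realized by a medium of arbitrarily weak contrast.

\begin{lem}\label{lem2}
Let $R\ge L+2$, $D=2R$ and $\eps,\zeta>0$. There are $\ell\ge1$ and smooth media $\sigma_k$, supported in $[0,\ell]$ and depending continuously on $k\in\cK$ in $C^\infty$, such that $|\sigma_k|\le\eps$ and the following holds. The multiplier $\sH=e^{Ds}\sT-\hat k$ satisfies $\sH/s\in L^2(i\R)$. Whenever
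$$\|f\|_{H^1}^2+\int_{-\infty}^0|\xi|^{1/2}f^2\,d\xi\le1,$$
one has
\begin{itemize}
\item[(i)] $|\sH f|+|(\sH/s)f|\le\zeta$ in $(-\infty,L+1]$;
\item[(ii)] $|\sH f|+|\sR f|\le\zeta$ in $\R$, if $f$ is supported in $[-R-1,R+1]$.
\end{itemize}
Furthermore,
\begin{itemize}
\item[(iii)] $\|\sH h\|_{L^2(-1,L+1)}\le\zeta\|h\|_{L^2}$ for all $h\in L^2$ supported in $[-R,R]$.
\end{itemize}
\end{lem}

\begin{proof}
All the choices below are uniform in $k\in\cK$, by compactness. Let $\mathcal A$ be the Banach algebra of transforms of measures on $[0,\infty)$, normed by the total variation with weight $1+\xi$. This norm controls the $C^1(i\R)$ norm.

{\it Step 1: the shape of one layer.} Put $F(s)=\hat k(s)e^{-Ds}$ and $s_M=s/(1+s/M)^2$. Since $1/s_M=1/s+2/M+s/M^2$, the map $s\mapsto s_M$ preserves the closed right half-plane. There $|F'(s)|\le C(1+|s|)^{-2}$, and on $i\R$ one has $|s_M'|/|s_M|^2=\omega^{-2}+M^{-2}$. Hence
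\begin{equation}\label{lip0}
\sup_{\omega}\big|\partial_\omega\big(F(s_M)-F(s)\big)\big|\to0\quad\hbox{as }M\to\infty.
\end{equation}
By \eqref{outer}, we can write $F(s_M)=e^{-K(s)}$, where $K$ is analytic near the closed right half-plane, including at $\infty$, with $K(0)=K(\infty)=0$ and $\re K\ge D\re s_M$. The function $\re K(i\omega)$ is thus even and positive, except for double zeros at $0$ and $\infty$. Therefore
$$\hat q_0(2i\omega)=i\omega\big(2\omega^{-2}\re K(i\omega)\big)^{1/2}$$
is a smooth symbol of order $-1$. It defines a real function $q_0\in L^1((1+|y|)dy)$ with zero integral. For any such function $q$, set
$$K_q(s)=\iint_{y<y'}q(y)q(y')e^{-2s(y'-y)}\,dy\,dy'.$$
Then $\re K_q(i\omega)=\frac12|\hat q(2i\omega)|^2$. The bounded analytic functions $K_{q_0}$ and $K$ have the same real part on $i\R$ and vanish at $0$, so they are equal. The map $q\mapsto K_q$ is continuous from $L^1((1+|y|)dy)$ to $\mathcal A$. By truncating $q_0$, mollifying it and correcting its integral, we obtain $q_1\in C_c^\infty$, continuous in $k$ and with zero integral, such that $K_{q_1}$ is as close to $K$ as we wish.

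A \emph{layer} is a translate of the medium with $q=N^{-1/2}q_1$, where $N$ is a large integer. Its amplitude is $O(N^{-1/2})$. Let $\mathsf t$ and $\mathsf r$ be its transmission and reflection multipliers. The Volterra series for the ordinary differential system obtained from \eqref{lin} gives
$$1/\mathsf t=1+N^{-1}K_{q_1}+O(N^{-2}),\qquad\mathsf r=O(N^{-1/2})\qquad\hbox{in }\mathcal A.$$
Thus $\mathsf t^N\to e^{-K_{q_1}}$ in $\mathcal A$. In view of \eqref{lip0}, given $\zeta'>0$, we can ensure for all large $N$ that $\mathsf E=\mathsf t^N-F$ satisfies
$$\mathsf E(0)=0,\qquad|\mathsf E|\le2,\qquad|\partial_\omega\mathsf E|\le\zeta'.$$
It follows that
\begin{equation}\label{E1}
\|\mathsf Ef\|_{L^\infty}+\|(\mathsf E/s)f\|_{L^\infty}\le C\sqrt{\zeta'}\,\|f\|_{H^1}.
\end{equation}
The commutator $[\xi,\mathsf E]$ has norm at most $\zeta'$ in $L^2$. Writing $(\xi-\xi')^{-1}=\int_0^\infty e^{-\tau(\xi-\xi')}d\tau$ for $\xi-\xi'\ge1$, we also get
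\begin{equation}\label{E2}
\|\mathbf 1_{(R+1,\infty)}\,\mathsf E\,\mathbf 1_{(-\infty,R)}\|_{L^2\to L^2}\le\zeta'.
\end{equation}

{\it Step 2: stacking $N$ layers.} We add the layers one at a time, from left to right, leaving gaps of length at least $S$. Suppose that the first $j$ layers occupy $[0,\ell_j]$ and have multipliers $\sT_j$ and $\sR_j$. Let $\sR_j'$ be their reflection multiplier for waves coming from the right, measured at $\ell_j$. If the next gap is $S_j$, summing the multiple reflections gives
$$\sT_{j+1}=\mathsf t\,\sT_j+\frac{\mathsf t\,\sT_j\sR_j'\mathsf r\,e^{-2S_js}}{1-\sR_j'\mathsf r\,e^{-2S_js}},\qquad
\sR_{j+1}=\sR_j+\frac{\sT_j^2\,\mathsf r\,e^{-2(\ell_j+S_j)s}}{1-\sR_j'\mathsf r\,e^{-2S_js}}.$$
Both fractions are bounded by $2|\mathsf r|\le CN^{-1/2}\min(1,|\omega|)$, and both are causal with a delay of at least $2S_j$.

Let $e_j$ be the supremum of $\|(\sT_j-\mathsf t^j)f\|_{L^\infty}$ over $k\in\cK$ and over the functions $f$ in (ii). The transforms of these functions form a precompact subset of $L^1(i\R)$. Hence $\mathsf t(\sT_j-\mathsf t^j)f$ tends to $0$ at $+\infty$, uniformly in $k$ and $f$. The new contribution is at most $CN^{-1/2}$ and vanishes for $\xi<2S_j-R-1$. If $S_j$ is large enough, we thus have
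$$e_{j+1}\le\max\big((1+C/N)e_j,\,2CN^{-1/2}\big).$$
As $e_1=0$, we find $e_N=O(N^{-1/2})$. The same argument gives $\|\sR_Nf\|_{L^\infty}=O(N^{-1/2})$. Since $e^{-Ds}\sH=\mathsf E+(\sT_N-\mathsf t^N)$, this and \eqref{E1} give (ii), and $|\sigma_k|\le\eps$, for small $\zeta'$ and large $N$.

Finally, $|\sT_N-\mathsf t^N|\le\min(2,C\sqrt N|\omega|)$ whatever the gaps, and this multiplier is causal with delay $2S$. Its contribution to (i) depends only on the restriction of $f$ to $(-\infty,D+L+1-2S)$. After a smooth cutoff, this part of $f$ is bounded in $H^1$ and is $O(S^{-1/4})$ in $L^2$. The contribution therefore tends to $0$ as $S\to\infty$, and the contribution to (iii) vanishes for large $S$. We conclude with \eqref{E1} and \eqref{E2}.
\end{proof}

It remains to adapt $k$ to the incident wave. Let $\eta>0$ be small, let $\Lambda$ be large depending on $\eta$, and set $R=\Lambda^2$ and $Z=[0,\Lambda^{-1/15}]$. We say that $f$ is \emph{sharp} if
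\begin{equation}\label{sharp}
\int_Zf\ge1-\eta,\qquad\int_Z|f|\le1+\eta,\qquad\int_{J\setminus Z}|f|\le\eta
\end{equation}
for all unit intervals $J\subset[-R,R]$. Fix a compact interval $I'\subset(0,L)$ which contains $I$ in its interior.

\begin{lem}\label{lem3}
To each sharp function $f$ one can associate $k=\mathcal F(f)\in\cK$, depending continuously on $f|_{[-L,L]}\in L^1$, such that
$$\|k-k_0\|_*\le C\eta,\qquad|k*f-k_0|\le C\Lambda^{-6/5}\ \hbox{ in }I',$$
where $C$ does not depend on $\eta$ or $\Lambda$.
\end{lem}

\begin{proof}
Let $f_L=f\mathbf 1_{[-L,L]}$, so that $k*f=k*f_L$ in $[0,L]$, and let $\Pi$ be the projection on the frequencies $|\omega|\le\Lambda^{1/20}$. By \eqref{sharp}, $|\hat f_L-1|\le C\eta$ at these frequencies. Choose $\chi,\chi_1\in C_c^\infty(0,L)$ with $\chi=1$ and $\chi_1=0$ in $I'$, and $\int\chi_1=1$. The operator
$$\mathcal Lh=\chi\,\Pi(h-h*f_L)-\chi_1\int\chi\,\Pi(h-h*f_L)$$
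has norm at most $C\eta$ for $\|\cdot\|_*$. Hence $k=(1-\mathcal L)^{-1}k_0$ belongs to $\cK$, is continuous in $f_L$ and satisfies the first estimate. In $I'$ one has $k*f_L-k_0=(1-\Pi)(k*f_L-k)$, which is bounded by $C\Lambda^{-24/20}$.
\end{proof}

\section{Transfer of a compression wave to smaller scales}\label{sec3}

We first describe one step of the cascade, and then iterate it. By Lemma~\ref{lem1}, we fix a \emph{shifting} model, with gain $a_0<1$ and an offset $b_0\ne0$ of the desired sign, and an \emph{amplifying} model, with gain $a_1\ge21/20$ and offset $|b_1|\le|b_0|/100$. From now on, $C$ denotes constants which depend only on $\gamma$ and on these two models. We choose $\eta$ small, and then $\Lambda$ large. We set
$$R=\Lambda^2,\qquad D=2R,\qquad J_0=\Lambda^{-11/10},\qquad Y=1-J_0,$$
and we take the media of Lemma~\ref{lem2} with $\eps\le1$ and $\zeta=\Lambda^{-6}$. The amplitude $\delta$ is chosen last.

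Let $y_0=-\delta^{-1/2}$ and
$$\Delta=\{(t,y):\ 0\le t\le1.2/\delta,\ |y|\le10/\delta-2t\}.$$
A solution of \eqref{euler} is \emph{$\delta$-admissible} if $\Phi(0,y_0)=1$, if $\xi\mapsto\alpha(0,y_0-\xi)$ is sharp, and if the following inequalities hold on the base of $\Delta$, where $\xi=y_0-y$:
\begin{gather}
\int(\alpha^2+\beta^2)\le\Lambda^{1/2},\qquad\int(\alpha_t^2+\beta_t^2)\le\Lambda^{13/5},\label{A1}\\
\int_{|\xi|>R}\alpha^2+\int\beta^2\le\Lambda^{-1/4},\qquad\int_{|\xi|>R}\alpha_t^2+\int\beta_t^2\le1,\label{A2}\\
\int_{\xi<0}|\xi|^{1/2}(\alpha^2+\beta^2)\le\Lambda.\label{A3}
\end{gather}

Let $k_0$ be one of the two models, and put $\delta'=a\delta$ and $t_\circ=2\delta^{-1/2}$. We give the \emph{label} $\xi$ to the $D_+$-characteristic through the point $(t_\circ,\delta^{-1/2}-D-\xi)$. Let $T$ be the time at which the characteristic with label $\xi_*$ reaches the point
$$y_1=Y/\delta-\Lambda^{-1}(\delta')^{-1/2}.$$
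Let $\Delta^*$ be obtained from $\Delta$ by removing the set
\begin{equation}\label{cone}
\big\{t>T,\ |y-Y/\delta|<3/(\Lambda\delta')+2(t-T)\big\}.
\end{equation}

\begin{prop}\label{prop1}
The following holds for all small $\delta$. Consider a smooth $\delta$-admissible solution. Assume that $\sigma=\sigma_k$ in $[-10/\delta,Y/\delta]$, where $k=\mathcal F(\alpha(0,y_0-\cdot))$. Assume that the part of the support of $\sigma$ to the right of $Y/\delta$ lies in $[Y/\delta,1.5/\delta]$ and has measure at most $\max\ell$, the maximum being taken over the two models. Assume also that $z$ equals a constant $z_\infty$ for $y\ge1.5/\delta$. Then, as long as the solution exists:

$a)$ $|\alpha|,|\beta|\le4/J_0$ and $\Phi=1+O(\delta^{1/2})$ in $\Delta^*$, and $0.9\le\delta T\le1.1$;

$b)$ with $\lambda=\Phi(T,y_1)$, the rescaled solution
\begin{equation}\label{resc}
(t',y')\mapsto\lambda^{-1}(\Phi,\Psi)\Big(T+\frac{t'}{\Lambda\lambda^n},\,\frac Y\delta+\frac{y'}\Lambda\Big)
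\end{equation}
is $\delta'$-admissible;

$c)$ $|w(T,y_1)-w(0,y_0)-2b\delta/n|\le C\eta\delta$ and $|z(T,y_1)-z_\infty|\le\eta\delta$.
\end{prop}

\begin{proof}
It suffices to consider a sequence of such solutions with $\delta\to0$, and to prove the conclusions along a subsequence. The symbols $O$ and $o$ refer to this limit, and may depend on all the other parameters. Constants will never depend on the derivatives of $\sigma$ in $y\ge Y/\delta$.

Let the \emph{window} $\cW$ be the union, for $t_\circ\le t\le T$, of the characteristics with labels in $[-1,L+1]$. We argue by continuity in time under the assumptions
\begin{equation}\label{boot}
\begin{array}{l}
|c-1|\le1/2\ \hbox{ and }\ |\alpha|,|\beta|\le4/J_0\ \hbox{ in }\Delta^*,\\[3pt]
\hbox{for }t\ge t_\circ:\quad|\beta|\le1\ \hbox{ in }\Delta^*\ \hbox{ and }\ |\alpha|\le1\ \hbox{ in }\Delta^*\setminus\cW.
\end{array}
\end{equation}
The estimates below improve these bounds, and also establish them at $t=0$ and $t=t_\circ$.

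\medskip
{\it Step 1: energy estimates.} Differentiating \eqref{ric} gives
\begin{equation}\label{ric2}
D_+\alpha_t=cq\beta_t+\delta g(3\alpha+\beta)\alpha_t+\delta\alpha^2(g_t-gc_t/c),
\end{equation}
and a similar equation for $\beta_t$, with the coupling term $-cq\alpha_t$. The last term is $O(\delta^2|\alpha|)$. Let $\psi_\pm\ge0$ be weights which coincide on the support of $q$. The coupling terms then cancel in the energy identity, and no characteristic enters $\Delta^*$ except through its base. For $(A,B)=(\alpha,\beta)$, with integrals over the time sections of $\Delta^*$, we obtain
\begin{equation}\label{en}
\frac d{dt}\int(\psi_+A^2+\psi_-B^2)\le\int(A^2D_+\psi_++B^2D_-\psi_-)+C\delta\int(|\alpha|+|\beta|)(\psi_+A^2+\psi_-B^2).
\end{equation}
For bounded weights, the same holds for $(A,B)=(\alpha_t,\beta_t)$, up to $O(\delta^2)$. Discontinuous weights are allowed by approximation. In particular, all four functions are $O(1)$ in $L^2_y$.

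Consequently $\Phi_t$ and $\Phi_y$ are $O(\delta)$ in $L^2_y$. Comparing $\Phi$ with its averages over fixed intervals of length $\delta^{-1}$ or $\delta^{-1/2}$, we get
\begin{equation}\label{phi}
\Phi=1+O(\delta^{1/2})\ \hbox{ in }\Delta^*,\qquad\Phi=1+O(\delta^{3/4})\ \hbox{ for }t\le t_\circ,\ |y|\le5\delta^{-1/2}.
\end{equation}
By \eqref{euler}, the $y$-derivatives of $m^{\mp1/2}\sqrt c\,(\alpha\pm\beta)$ are bounded by $C(|\alpha_t|+|\beta_t|+\delta\alpha^2+\delta\beta^2)$. Hence, on any interval of length at least $1$,
\begin{equation}\label{sob}
\sup(\alpha^2+\beta^2)\le C\|(\alpha,\beta)\|_{L^2}\big(\|(\alpha,\beta)\|_{L^2}+\|(\alpha_t,\beta_t)\|_{L^2}\big)+o(1).
\end{equation}
Where $q=0$, this holds for $\alpha$ and $\beta$ separately. For $t\le t_\circ$ the energies grow by $o(1)$ at most. So \eqref{A1} and \eqref{sob} give $|\alpha|,|\beta|\le C\Lambda^{31/40}<1/J_0$ up to that time.

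\medskip
{\it Step 2: crossing the filter.} Along a subsequence, $\alpha(0,y_0-\cdot)$ converges locally uniformly to a sharp function $f\in H^1(\R)$, and $\alpha_t(0,y_0-\cdot)$ converges weakly to $f'$. The bounds \eqref{A1}--\eqref{A3} pass to $f$ and $f'$. The kernels converge to $k=\mathcal F(f)$. We let $\sT$, $\sR$, $\sH$ correspond to this $k$, and we put $G=(\sT f)(\cdot+D)$.

For $t\le t_\circ$, both $(\alpha,\beta)$ and $(\alpha_t,\beta_t)$ differ by $o(1)$ in $L^2_y$ from the solutions of the linear system
\begin{equation}\label{linc}
D_+A=cqB,\qquad D_-B=-cqA
\end{equation}
with the same initial values. The energy of \eqref{linc} grows at most by a factor $1+o(1)$. Scalar products of two solutions are conserved up to $o(1)$ if one of them stays away from the sides of $\Delta$. By \eqref{phi}, a solution of \eqref{lin} which is bounded in $H^1_y$ and supported in $|y|\le5\delta^{-1/2}$ solves \eqref{linc} up to an error $O(\delta^{1/4})$ in $L^1_tL^2_y$.

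We test against such solutions, with fixed compactly supported profiles at time $t_\circ$, centred at $\pm\delta^{-1/2}$. By \eqref{A3}, the initial energy in $y>0$ is $o(1)$, so no wave is incident from the right in the limit. Using the local $H^1$ bounds, we get, locally uniformly in $\xi$,
\begin{equation}\label{conv}
(\alpha,\beta)(t_\circ,\delta^{-1/2}-D-\xi)\to(G(\xi),0),\qquad\beta(t_\circ,-\delta^{-1/2}+\xi)\to\sR f(\xi).
\end{equation}
Any local limit of $(\alpha,\beta)(t-y_0,y)$ solves \eqref{lin}. By \eqref{conv}, it agrees for $y>\ell$ with the scattering solution with incident wave $f$. It then agrees with it everywhere, since \eqref{lin} is also hyperbolic in the $y$ direction.

We need more precise information on $\alpha_t$. Split the initial value of $(\alpha_t,\beta_t)$ into three parts: the part bounded in \eqref{A2}, the wave $(f'\mathbf 1_{[-R,R]},0)$, and a remainder $(h,0)$, where $h$ is supported in $|\xi|\le R$ and tends weakly to $0$. By the above and by density, the second part is scattered according to $\sT$ and $\sR$, up to $o(1)$.

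We claim that the third part crosses the filter freely. Let $D_+A^0=0$ with initial value $h$, and $D_-B^0=-cqA^0$ with initial value $0$. The value of $B^0$ is an integral of $h$ against a bounded weight which converges almost everywhere, since the two families of characteristics are transversal. Thus $B^0$ is bounded and tends to $0$ pointwise in characteristic coordinates. It is carried by a strip of bounded width. So $cqB^0\to0$ in $L^1_tL^2_y$, and the solution of \eqref{linc} issued from $(h,0)$ is $(A^0,0)+o(1)$. This proves the claim. The function $A^0$ is carried by labels $\xi\le R-D+1$, and therefore misses the window.

On $[-1,L+1]$, the function $k*(f'\mathbf 1_{[-R,R]})=k'*f$ is bounded by $C$, because $f$ is sharp. Lemma~\ref{lem2}~(iii) and \eqref{A2} now give
\begin{equation}\label{win}
\int_{\cW\cap\{t=t_\circ\}}\alpha_t^2\le C.
\end{equation}
The same splitting applies to $(\alpha,\beta)$, with a remainder which tends to $0$ strongly. We deduce that there is $R_1$, independent of $\delta$, such that at time $t_\circ$
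\begin{equation}\label{far}
\int_{|y-\delta^{-1/2}|>R_1}\!\!A^2+\int_{|y+\delta^{-1/2}|>R_1}\!\!B^2\le
\begin{cases}5\Lambda^{-1/4}&\hbox{for }(A,B)=(\alpha,\beta),\\ 5&\hbox{for }(A,B)=(\alpha_t,\beta_t).\end{cases}
\end{equation}

Let us describe $G=k*f+\sH f$. By \eqref{sharp}, \eqref{A2} and Lemma~\ref{lem3}, $|k*f-k_0|\le C\eta$ in $\R$. Cut $f$ smoothly into a part supported in $[-R-1,R+1]$ and a part supported in $|\xi|\ge R$. Lemma~\ref{lem2}~(ii) applies to the first. By \eqref{A2} and interpolation, any multiplier bounded by $2$ maps the second to a function bounded by $C\Lambda^{-1/16}$. Using also Lemma~\ref{lem2}~(i), we find
\begin{equation}\label{G}
|G-k_0|+|\sR f|\le C\eta\ \hbox{ in }\R,\qquad|G-k_0|\le J_0/5\ \hbox{ in }I'.
\end{equation}
For small $\eta$, it follows that $G\le1+J_0/5$ in $\R$. By \eqref{sob}, \eqref{conv}, \eqref{far} and \eqref{G}, at time $t_\circ$ we have $|\beta|\le1/4$ everywhere and $|\alpha|\le1/4$ outside the window.

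Finally, with $\xi$ denoting the label,
\begin{equation}\label{ahead}
\int_{\xi<-1}|\xi|^{1/2}(\alpha^2+\beta^2)(t_\circ,y)\,dy\le C\Lambda.
\end{equation}
For $\xi<-2D$, this follows from \eqref{en}, with both weights equal to that of \eqref{A3} transported by $D_+$. For $-2D\le\xi\le-1$, use \eqref{conv}, the bound $|G-k*f|\le\Lambda^{-4}$, and \eqref{A3}, noting that $k*f(\xi)$ involves only values of $f$ to the left of $\xi$.

\medskip
{\it Step 3: steepening.} Let $y=\Gamma(t)$ be the characteristic with label $-\delta^{-1/4}$. On a characteristic which stays in the homogeneous region $\ell<y<Y/\delta$, equations \eqref{ric} and \eqref{ric2} and the identity $D_+\ln\sqrt c=\delta g\beta$ give
\begin{equation}\label{jac}
\alpha=\frac{\alpha(t_\circ)}J,\qquad|y_\xi|=(1+o(1))J,\qquad\alpha_t=(1+o(1))\frac{\alpha_t(t_\circ)}{J^3}+O(\delta),
\end{equation}
where $J=1-\alpha(t_\circ)\,\delta\int_{t_\circ}^tg\le C$. Hence $\Gamma$ stays within a distance $C\delta^{-1/4}$ of the window, and both remain in the homogeneous region up to time $T$. By \eqref{phi}, $\delta T=Y+o(1)$. Therefore, in the window,
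\begin{equation}\label{J}
J\ge J_0/2\ \hbox{ for }t\le T,\qquad J=1-YG(\xi)+o(1)\ \hbox{ for }t=T.
\end{equation}
In particular $|\alpha|\le3/J_0$ in $\cW$.

Apply \eqref{en} with $\psi_+=\psi_-$ equal to a function of the label which is affine and decreasing on $[-1,L+1]$ and constant on either side. Then $D_+\psi_+=0$, and $D_-\psi_-\le-1/C$ in $\cW$. It follows that $\iint_\cW(\beta^2+\beta_t^2)=O(1)$.

Now take weights such that $D_\pm\psi_\pm\le0$, with $\psi_+=0$ and $\psi_-\le1$ in $\cW$. The contribution of $\cW$ to the last term of \eqref{en} has time integral $O(\delta)$. Elsewhere $|\alpha|,|\beta|\le1$. So the weighted energy at any later time is at most $C$ times its value at $t_\circ$, plus $o(1)$. We use this for three pairs of weights:
\begin{align}
\psi_+&=\mathbf 1_{\{y<\ell\}}+\mathbf 1_{\{y>\Gamma(t)\}},&\psi_-&=\mathbf 1_{\{y>0\}};\label{w1}\\
\psi_+&=1-\mathbf 1_\cW,&\psi_-&=1;\label{w2}\\
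\psi_+&=|\xi|^{1/2}\mathbf 1_{\{\xi<-1\}},&\psi_-&=\psi_+.\label{w3}
\end{align}
The last pair is used only for $(\alpha,\beta)$ and $t\le T$. For $t>T$, the condition $y>\Gamma(t)$ is understood as selecting the right component of $\Delta^*$.

By \eqref{far}, the two energies with weights \eqref{w1} remain bounded by $C\Lambda^{-1/4}$ and $C$. From \eqref{sob}, $|\alpha|\le C\Lambda^{-1/16}\le1/4$ where $\psi_+=1$, and likewise $|\beta|\le1/4$ where $\psi_-=1$. It remains to bound $\beta$ for $y<0$, and $\alpha$ for $\ell<y<\Gamma(t)$ outside $\cW$. There $q=0$, and each characteristic starts, at time $t_\circ$ or at an end of the filter, with a value at most $1/4$ in modulus. Since $\delta\int g\,dt\le1.3$, the Riccati equations keep this value below $1/2$. All the assumptions \eqref{boot} have been improved, and part~a) follows.

\medskip
{\it Step 4: admissibility at the next scale.} Up to factors $1+o(1)$, the rescaling \eqref{resc} divides $(\alpha,\beta)$ by $a\Lambda$ and $(\alpha_t,\beta_t)$ by $a\Lambda^2$. It thus divides the two energies by $a^2\Lambda$ and $a^2\Lambda^3$. The new variable is $\xi'=\Lambda(y_1-y)$, and the window lies in $|\xi'|\le C\Lambda\le R$.

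By \eqref{win}, \eqref{jac} and \eqref{J}, the contributions of $\alpha$ and $\alpha_t$ in the window to the new energies are at most
$$C\Lambda^{-1}J_0^{-1}=C\Lambda^{1/10},\qquad C\Lambda^{-3}J_0^{-5}=C\Lambda^{5/2}.$$
By \eqref{w2} and \eqref{A1}, all other contributions are at most $C\Lambda^{-1/2}$ and $C\Lambda^{-2/5}$. This proves \eqref{A1} and \eqref{A2}.

Outside the window $|c_y|\le C\delta$, so that $|\xi'|\le C\Lambda|\xi|$ for labels $\xi<-1$. By \eqref{ahead} and \eqref{w3}, the new integral in \eqref{A3} is at most $C\Lambda^{1/2}+C\Lambda^{1/2+1/10}\le\Lambda$.

To check sharpness, observe from \eqref{jac} that the new measure $\alpha\,d\xi'$ is, on $|\xi'|\le R$, the image of $(a^{-1}G(\xi)+o(1))\,d\xi$. On $I$ we have $J\le2J_0$. Hence $I$ is mapped into $[0,C\Lambda^{-1/10}]\subset Z$, and its mass differs from $1$ by at most $J_0$. Fix $\iota>0$, small compared with $\eta$. By \eqref{G}, outside the $\iota$-neighbourhood of $I$ we have $J\ge c_\iota>0$, with $c_\iota$ independent of $\Lambda$ for large $\Lambda$. The labels outside $I$ which are mapped into a given unit interval thus have measure at most $2\iota+2/(c_\iota\Lambda)$. As $|G|\le C$, \eqref{sharp} follows. Part~b) is proved.

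\medskip
{\it Step 5: the change of level.} By \eqref{w3} and \eqref{sob}, $\alpha=o(1)$ uniformly for $y\ge Y/\delta$ and $t_\circ\le t\le T$. Follow the $D_-$-characteristic backwards from $(T,y_1)$ until it reaches $y=1.5/\delta$, which happens at a time larger than $t_\circ$. It spends a time $O(1)$ in the support of $\sigma$. So \eqref{wz} gives $z(T,y_1)=z_\infty+o(\delta)$.

Where $\sigma=0$, one has $w_y=-2\delta\alpha/(n\sqrt c)$. Using \eqref{wz} along the characteristic with label $\xi_*$, and the convergence to the scattering solution $(\alpha_f,\beta_f)$, we see that $n(w(T,y_1)-w(0,y_0))/(2\delta)$ tends to
$$\int_0^{D+\xi_*}f+\int_0^\ell(m^{-1/2}-m^{1/2})\,\beta_f(y+D+\xi_*,y)\,dy.$$
If $f\in C_c^\infty(\R)$, the scattering solution vanishes in the distant past, and the linear version of \eqref{wz} shows that this quantity equals $\int_{-\infty}^{\xi_*}G-\int_{-\infty}^0f$, that is,
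$$\int_{-L}^Lf(\xi)\Big(\int_{-\infty}^{\xi_*-\xi}k-\mathbf 1_{\{\xi<0\}}\Big)d\xi+\big((\sH/s)f\big)(\xi_*).$$
Both displayed expressions are continuous for the $L^2$ norm of $f$, so they agree for our $f$ as well. By \eqref{sharp} and Lemmas~\ref{lem2}~(i) and~\ref{lem3}, the last one differs from $b$ by at most $C\eta$. This proves part~c).
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th2}]
We may assume that $P\ne1$, and we take $b_0$ of the sign of $P-1$. Fix a small $\delta$ and set $\delta_0=\delta$. At step $j$, use the shifting model if $\delta_j\ge\delta$ and the amplifying model otherwise, and multiply $\delta_j$ by the corresponding gain to get $\delta_{j+1}$. Then $a_0\delta\le\delta_j\le a_1\delta$. The runs of consecutive amplifying steps have bounded length, and the sum of the $\delta_j$ over such a run is at most $a_1\delta/(a_1-1)\le21\delta$.

Let $\cK_j$ be the set of kernels attached to the model of step $j$. Given a number of steps $j_*$ and ${\bf k}=(k_j)\in\mathcal C_0:=\prod_{j<j_*}\cK_j$, define the medium
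$$\sigma(y)=\sum_{j<j_*}\sigma_{k_j}\big(\Lambda^j(y-Y_j)\big),\qquad Y_0=0,\quad Y_{j+1}=Y_j+\frac{Y}{\Lambda^j\delta_j}.$$
In the variable $\Lambda^j(y-Y_j)$, it satisfies the support assumptions of Proposition~\ref{prop1} with amplitude $\delta_j$.

As initial condition we take $\Psi=\Phi-1$, where $\Phi=1$ for $y\ge y_0$ and where, on $[-20/\delta,y_0]$, the function $\alpha(0,y_0-\cdot)$ is a standard smooth bump of mass $1$ supported in $Z$. Further to the left, $\Phi$ returns monotonically to $1$. This last part is a simple rarefaction wave, which stays smooth and does not reach $\Delta$. The initial condition is $\delta$-admissible, it satisfies $|\Phi-1|+|\Psi|\le C\delta$, and $z=1$ to the right of the support of $\sigma$ at all times.

We define by induction compact sets $\mathcal C_j\subset\mathcal C_0$ with the following property. For ${\bf k}\in\mathcal C_j$, the solution is smooth up to a time $t_j$, at which it is $\delta_j$-admissible after $j$ rescalings \eqref{resc}. Here $t_0=0$. Given $\mathcal C_j$, let $F_j({\bf k})\in\cK_j$ be the kernel that Lemma~\ref{lem3} associates with this admissible state. The map $F_j$ is continuous on $\mathcal C_j$, because smooth solutions and their characteristics depend continuously on the coefficients. We put
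$$\mathcal C_{j+1}=\{{\bf k}\in\mathcal C_j:\ k_j=F_j({\bf k})\}.$$

For ${\bf k}\in\mathcal C_{j+1}$, Proposition~\ref{prop1} applies to the steps $0,\dots,j$. Let $\Delta_0,\dots,\Delta_j$ be the corresponding trapezoids in the original variables. By part~a), for large $\Lambda$, the top of $\Delta_{i+1}$ is lower than that of $\Delta_i$. Up to the top of $\Delta_{i+1}$, the set \eqref{cone} removed from $\Delta_i$ is contained in $\Delta_{i+1}$. Outside $\Delta_0$, the solution consists of constant states and of the rarefaction wave. Part~a) therefore bounds $\Phi$, $1/\Phi$ and the first derivatives of $(\Phi,\Psi)$ on the whole line, until the end $t_{j+1}$ of step $j$. By the usual continuation criterion for symmetric hyperbolic systems, the solution is smooth up to that time. Part~b) completes the induction.

Let us check that $\mathcal C_{j_*}$ is not empty. By Dugundji's extension theorem, each $F_j$ extends to a continuous map from $\mathcal C_0$ to the convex set $\cK_j$. By Schauder's theorem, the product of these extensions has a fixed point in the compact convex set $\mathcal C_0$. This point belongs successively to $\mathcal C_1,\dots,\mathcal C_{j_*}$.

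Consider the corresponding solution. Let $\lambda_j$ be the value of $\Phi$ at time $t_j$ and at the point which plays the role of $y_0$ in step $j$. Since $\Phi=(w+z)/2$, part~c) of the proposition gives
$$\Big|\ln\frac{\lambda_{j+1}}{\lambda_j}-\frac{b\,\delta_j}n\Big|\le C\eta\,\delta_j,$$
where $b$ is the offset of the model used. For small $\eta$, a shifting step and the run of amplifying steps which follows it move $\ln\lambda_j$ by at least $|b_0|\delta/(2n)$, in the direction of $b_0$. Hence
\begin{equation}\label{drift}
\operatorname{sgn}(b_0)\ln\lambda_j\ge\delta\,(j/C-C)\qquad\hbox{for }j\le j_*.
\end{equation}
None of the parameters depends on $j_*$. For large $j_*$, the pressure at time $t_{j_*}$ thus takes the value $P$, by the intermediate value theorem. Finally $\|U_0-\overline U\|_{L^\infty}\le C(\eps+\delta)$, and both $\eps$ and $\delta$ can be taken arbitrarily small.
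\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor1}]
For part~a), take $b_0<0$ in the above construction and let $j_*\to\infty$. Along a diagonal subsequence, every kernel $k_j$ and every time $t_j$ converges. The limiting times increase strictly to some $T_*\le1.2/\delta$. The media converge boundedly almost everywhere. On $[0,t_j]\times\R$, the functions $\ln\Phi$ and $\Psi$ are bounded and Lipschitz, uniformly in $j_*>j$. By the Arzel\`a--Ascoli theorem, we can pass to the limit in the weak form of the Euler system. The limit has the stated regularity, and \eqref{drift} shows that $\inf_x\rho(t_j,x)\to0$.

For part~b), we use the uniqueness theorem of Dafermos and DiPerna \cite{da,dp1} in its local form. For each compact set of states, there is a speed $S$ with the following property. If an entropy solution and a Lipschitz solution take their values in this set and have the same initial values on $|x-x_0|<d$, then they agree almost everywhere in $|x-x_0|<d-St$.

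Let $V_j$ be the solution of Theorem~\ref{th2} with $P=j$ and with $\eps/j$ in place of $\eps$. Choose compact sets of states which increase, whose interiors exhaust $\{v>0,\theta>0\}$, and such that the $j$-th one contains the range of $V_j$. Let $S_j$ be the corresponding speeds. The Euler system is invariant under translations and under dilations of $(t,x)$. We may therefore assume that $V_j$ is defined up to a time $T_j\le1/j$, and that $V_j-\overline U$ is supported in the cone $|x-2^{-j}|<2^{-j-2}-S_jt$. The bases of these cones are disjoint, so
$$U_0=\overline U+\sum_{j\ge1}\big(V_j(0,\cdot)-\overline U\big)$$
is continuous and within $\eps$ of $\overline U$. A bounded entropy solution with this initial condition would agree with $V_j$ in the $j$-th cone, for all large $j$. Its pressure would then be unbounded, which is a contradiction.
\end{proof}

\section{Unbounded viscous flows at large time}\label{sec4}

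We now transfer Theorem~\ref{th2} to the viscous system, by placing very flat copies of inviscid solutions far from each other. We use Kazhikhov's theorem \cite{ka}: if $U_0-\overline U\in H^1(\R)$ and $v_0,\theta_0$ are positive, then \eqref{nsf} has a unique global strong solution. On each bounded time interval, $U-\overline U$ is bounded in $H^1$, and $v,\theta$ are bounded away from $0$. Higher Sobolev regularity of $U_0-\overline U$ is propagated, by the standard energy estimates.

\begin{proof}[\bf Proof of Theorem~\ref{th1}]
We begin with a classical stability estimate. Replace $(\mu,\kappa)$ by $(\nu\mu,\nu\kappa)$, where $0<\nu\le1$, and write the third equation as
$$\frac{\theta_t}{\gamma-1}+\frac\theta vu_x=\nu\kappa\Big(\frac{\theta_x}v\Big)_x+\nu\mu\frac{u_x^2}v.$$
Let $i\ge3$. Let $V$ be smooth on $[0,T]\times\R$, take its values in a compact set of states, and solve the system in the variables $(v,u,\theta)$ up to an error $E\in L^2(0,T;H^i)$. Let $U$ be the solution with the same initial value, which we assume to be a compactly supported perturbation of $\overline U$.

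The first-order part of the system is symmetrized by the diagonal matrix with entries $\theta/v^2$, $1$ and $1/((\gamma-1)\theta)$. Let $\mathcal E$ be the square of the $H^i$ norm of $U-V=(\tilde v,\tilde u,\tilde\theta)$, computed with this weight. As long as $\mathcal E$ is small, integration by parts and the product estimates in $H^i$ give
$$\mathcal E'+c_1\nu\|(\tilde u_x,\tilde\theta_x)\|_{H^i}^2\le C_1\big(\mathcal E+\nu\,\mathcal E^{1/2}\|(\tilde u_x,\tilde\theta_x)\|_{H^i}+\|E\|_{H^i}^2\big).$$
The positive constants depend on the range and on the $C^{i+2}$ norm of $V$, but not on $\nu$. The middle term on the right can be absorbed. If $E$ is small enough, Gronwall's lemma yields
\begin{equation}\label{stab}
\sup_{0\le t\le T}\|U-V\|_{H^i}\le C_2\|E\|_{L^2(0,T;H^i)},
\end{equation}
with $C_2$ independent of $\nu$.

We construct by induction global smooth solutions $U^j$ of \eqref{nsf}, whose initial values equal $\overline U$ for large $|x|$, and times $T_j\ge T_{j-1}+1$. We start from $U^0=\overline U$ and $T_0=0$. Suppose that $U^{j-1}$ is known, and let $\eps_j$ be $2^{-j-3}$ times the minimum of $\eps$, of $1$, and of the infima of $v^{j-1}$ and $\theta^{j-1}$ on $[0,T_{j-1}]\times\R$. Let $P_j=j$ for even $j$ and $P_j=1/j$ for odd $j$. Theorem~\ref{th2} gives a smooth Euler flow $V$ on $[0,T]\times\R$ which starts within $\eps_j/4$ of $\overline U$ and reaches the pressure $P_j$ at time $T$.

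This flow solves the system with parameter $\nu$ up to an error $O(\nu)$ in every $H^i$. By \eqref{stab}, the corresponding viscous solution $V^\nu$ converges to $V$ as $\nu\to0$. The function $W(t,x)=V^\nu(\nu t,\nu x)$ solves \eqref{nsf}. We fix $\nu$ so small that $T_j:=T/\nu\ge T_{j-1}+1$, that
$$\|W-\overline U\|_{L^\infty}+\|W_x\|_{H^{r+j}}\le\eps_j/2\qquad\hbox{for }0\le t\le T_{j-1},$$
and that at some point the density and the temperature of $W(T_j,\cdot)$ are comparable to $P_j^{1/\gamma}$ and $P_j^{1-1/\gamma}$, with constants depending only on $\gamma$.

For large $X$, the function
$$U^{j-1}(t,x)+W(t,x-X)-\overline U$$
takes its values in a fixed compact set of states for $0\le t\le T_j$. It solves \eqref{nsf} up to an error which tends to $0$ in $L^2(0,T_j;H^i)$ as $X\to\infty$, for every $i$. Indeed, both perturbations range over compact subsets of every $H^i$. Let $U^j$ be the global solution with the same initial value. By \eqref{stab} with $\nu=1$, we can choose $X$ so that
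\begin{equation}\label{cauchy}
\|U^j-U^{j-1}\|_{L^\infty}+\|U^j_x-U_x^{j-1}\|_{H^{r+j}}\le\eps_j\qquad\hbox{for }0\le t\le T_{j-1},
\end{equation}
and so that, at some point $(T_j,x_j)$, the density and the temperature of $U^j$ are still comparable to $P_j^{1/\gamma}$ and $P_j^{1-1/\gamma}$.

By \eqref{cauchy} and the equations, the sequence $U^j$ converges with all its derivatives, uniformly in every strip, to a global solution $U$. Its initial value satisfies the required bound. It tends to $\overline U$ at infinity, being a uniform limit of functions equal to $\overline U$ for large $|x|$. By the choice of the numbers $\eps_j$, the ratios $v/v^j$ and $\theta/\theta^j$ lie in $[1/2,2]$ on $[0,T_j]\times\R$. Therefore $\rho(T_j,x_j)$ and $\theta(T_j,x_j)$ tend to $+\infty$ along the even integers, and to $0$ along the odd ones.
\end{proof}

\end{document}
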